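\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}{\begin{trivlist}\item[]{\it Proof.}}
{\hfill$\square$\end{trivlist}}

\def\mc{{\mathbb{C}}}
\def\mz{{\mathbb{Z}}}
\def\mpp{{\mathbb{P}}}
\def\alt{{\mathrm{Alt}_5}}
\def\Hom{{\mathrm{Hom}}}
\def\Ext{{\mathrm{Ext}}}

\begin{document}

\title{Rationality of the field of invariants\\ of five by five matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The field of conjugation invariants of two or more $5\times 5$ matrices is shown to be purely
transcendental over the base field, in every characteristic. Consequences are drawn for
semi-invariants, for the universal Jacobian of plane quintics, and for moduli spaces of quiver
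representations and of vector bundles.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $K$ be an infinite field, and write $M_n$ for the space of $n\times n$ matrices over $K$.
The group $GL_n$ acts on $M_n^m$ by simultaneous conjugation. We denote the field of invariant
rational functions by
\[
Z_{n,m}:=K(M_n^m)^{GL_n}.
\]
For $m\geq 2$ this is the center of the generic division algebra of degree $n$, and it has
transcendence degree $(m-1)n^2+1$. A problem going back to Procesi \cite{procesi} asks whether
$Z_{n,m}$ is {\it rational}, that is, purely transcendental over $K$. The essential case is $m=2$,
because $Z_{n,m}$ is purely transcendental over $Z_{n,2}$. The problem is surveyed in
\cite{lebruyn} and \cite{abgv}.

The answer is positive for $n=2$ (see \cite{procesi}), and Formanek proved the same for $n=3$ in
\cite{formanek3} and for $n=4$ in \cite{formanek4}. To our knowledge rationality has not been
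established for any other $n>1$, although weaker properties have. Saltman \cite{saltman} showed that
$Z_{n,2}$ is retract rational for prime $n$. Bessenrodt and Le Bruyn \cite{bessenrodt-lebruyn}
proved over $\mc$ that for $n=5$ and $n=7$ it is {\it stably} rational, so it becomes rational
after further indeterminates are adjoined; Beneish \cite{beneish} gave another proof. Together with
the reduction to prime powers due to Katsylo \cite{katsylo} and Schofield \cite{schofield1}, this
gives stable rationality for all divisors $n$ of $420$.

In the present paper we settle the case $n=5$: the field $Z_{5,m}$ is rational for every $m\geq2$ and
every $K$.

Our setup resembles the treatment of $3\times 3$ matrices by Domokos and Drensky
\cite{domokos-drensky}. They work with triples under left and right multiplication, and use an
additional symmetry of the triples to move the problem into a small subalgebra. There it becomes
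a classical statement on the Jacobian of the cubic $\det(t_1A_1+t_2A_2+t_3A_3)=0$. The conjugation
invariants are recovered by putting $A_3=I$. We also isolate a small object by means of an
additional symmetry, and it is again a Jacobian. The symmetry used in \cite{domokos-drensky} is the
group $GL_3$ mixing the three matrices; for a birational question transposition is the convenient
one.

So let $GL_n\times GL_n$ act on $M_n^m$, the element $(g,h)$ sending each component $A$ to
$gAh^{-1}$, and put
\[
F_{n,m}:=K(M_n^m)^{GL_n\times GL_n},\qquad F:=F_{5,3}.
\]
In Section~\ref{sec:lines} we show that $F$ is obtained by adjoining twenty indeterminates to a
subfield of transcendence degree six (Theorem~\ref{thm:reduction}). The subfield consists of the
$S_5$-invariant functions on the generalized Jacobian of a quintic made up of five lines. Apart from
this interpretation, the material of the section is known. It combines the lattice description of
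Procesi and Formanek \cite{procesi}, \cite{formanek3} with results of Lemire and Lorenz
\cite{lemire-lorenz} and of Lorenz, Reichstein, Rowen and Saltman \cite{lrrs}. We give proofs because
the exact number of indeterminates matters.

Section~\ref{sec:rational} contains the new step. Bessenrodt and Le Bruyn obtain stable rationality
by comparing $F$ with the field of symmetric functions in five variables whose product is $1$. We use
the same field, but we make the comparison without adjoining anything: the twenty indeterminates
already present in $F$ suffice. The reason is that the alternating group acts on the Jacobian of five
lines by permuting and inverting six coordinates. The outcome is Theorem~\ref{thm:main}. Only
integral lattices and Hilbert's Theorem~90 are involved, so the characteristic plays no role.

Finally, in Section~\ref{sec:conjugation} we return to conjugation invariants and list some moduli
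spaces whose rationality follows. The one numerical verification we need is displayed in the
Appendix.

\section{Reduction to the Jacobian of five lines}\label{sec:lines}

Throughout $G$ stands for the symmetric group $S_5$, and $\alt$ for its alternating subgroup. A
{\it lattice} is a $\mz G$-module that is free of finite rank over $\mz$, and $\mz^r$ carries the
trivial action. A {\it permutation lattice} has a basis permuted by $G$. A {\it signed permutation
lattice} has a basis permuted by $G$ up to signs. A lattice is faithful as soon as $\alt$ acts on it
non-trivially; this will be obvious for the lattices to which we apply it.

For a field $L$ with a $G$-action and a lattice $M$, let $L(M)$ be the field of fractions of the
group algebra of $M$ over $L$, with the induced action. Inside $L(M)$ we write $M$ multiplicatively.
The group $G$ acts trivially on $K$. Write
\[
M\approx N
\]
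if there is a $G$-equivariant $K$-isomorphism $K(M)\cong K(N)$. We stress that $M$ and $N$ then have
the same rank. Since $K(M\oplus M')=K(M)(M')$, the relation $M\approx N$ implies
$M\oplus M'\approx N\oplus M'$.

The next two statements are standard tools in the rationality theory of tori (compare
\cite{lenstra} and \cite{ct-sansuc}).

\begin{proposition}\label{prop:signed}
If $M$ is a faithful lattice and $P$ is a signed permutation lattice of rank $r$, then
$M\oplus P\approx M\oplus\mz^r$.
\end{proposition}

\begin{proof}
By induction on the number of orbits we may suppose that $G$ is transitive on the basis of $P$ up to
signs. Put $L:=K(M)$, and let $w\in L(P)$ be a basis element. Let $H$ be the stabilizer of the set
$\{w,w^{-1}\}$, and $H_0$ the stabilizer of $w$. If $H=H_0$, put $v:=w$. Otherwise $H_0$ has index
two in $H$. As $G$ is faithful on $L$, there is an element $u\in L^{H_0}\setminus L^H$. Let $u'\neq u$
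be its other conjugate under $H$, and put
\[
v:=\frac{uw+u'}{w+1}.
\]
In both cases $v$ is fixed by $H$, and $L(v)=L(w)$. Thus the $r$ conjugates of $v$ under $G$ are
algebraically independent generators of $L(P)$ over $L$. The group $G$ acts semilinearly on their
$L$-linear span. By Galois descent this span has a basis $z_1,\ldots,z_r$ fixed by $G$, and
$L(P)=L(z_1,\ldots,z_r)$.
\end{proof}

\begin{proposition}\label{prop:split}
Let $0\to M'\to M\to M''\to 0$ be an exact sequence of lattices with $M'$ faithful. Assume one of
the following:
\begin{itemize}
\item[(a)] $M''$ is a permutation lattice.
\item[(b)] For some prime $p$ there is a $G$-homomorphism $M\to M'$ whose restriction to $M'$ is
multiplication by $p$, and $M''$ has a basis permuted by a Sylow $p$-subgroup of $G$.
\end{itemize}
Then $M\approx M'\oplus M''$.
\end{proposition}

\begin{proof}
Put $L:=K(M')$, and let $\Gamma$ be the subgroup of $K(M)^{\times}$ generated by $L^{\times}$ and
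$M$. The exact sequence of $G$-modules
\begin{equation}\label{eq:pushout}
1\to L^{\times}\to\Gamma\to M''\to 0
\end{equation}
is the pushout of the given sequence along $M'\to L^{\times}$. Suppose that it splits. The splitting
sends a basis of $M''$ to algebraically independent generators of $K(M)$ over $L$, and gives an
equivariant isomorphism $K(M)\cong L(M'')$. So it suffices to prove the vanishing of the class $\xi$
of (\ref{eq:pushout}) in
\[
\Ext^1_{\mz G}(M'',L^{\times})=H^1(G,\Hom(M'',L^{\times})).
\]
If a subgroup $S$ of $G$ permutes a basis of $M''$, then by Shapiro's lemma
$H^1(S,\Hom(M'',L^{\times}))$ is a direct sum of groups $H^1(H,L^{\times})$ with $H\leq S$. These
vanish by Hilbert's Theorem~90. In case (a) we take $S=G$. In case (b) the class of the given
sequence is killed by $p$, hence $p\xi=0$. Restriction to a Sylow $p$-subgroup $S$ is injective on
$p$-torsion classes, so again $\xi=0$.
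\end{proof}

We turn to matrices. The map sending $(A_1,\ldots,A_{m+1})$ to
$(A_{m+1}^{-1}A_1,\ldots,A_{m+1}^{-1}A_m)$ shows that the specialization $A_{m+1}=I$ is an isomorphism
\begin{equation}\label{eq:specialization}
F_{n,m+1}\cong Z_{n,m}.
\end{equation}
Next we diagonalize $A_1$. Let $\Sigma$ be the variety of triples $(X,Y,I)$, where
$X={\mathrm{diag}}(x_1,\ldots,x_5)$ has distinct diagonal entries and $Y=(y_{ij})$ is arbitrary. Let
$N\subset GL_5$ be the group of monomial matrices. Conjugation maps $GL_5\times^N\Sigma$
bijectively, on geometric points, to the variety of pairs whose first member has distinct
eigenvalues. This map is \'etale, since the commutator with $X$ is invertible on the matrices with
zero diagonal. Hence it is an isomorphism, and restriction identifies $F$ with $K(\Sigma)^N$.

Let $U$ be the permutation lattice with basis $e_1,\ldots,e_5$. Put $s:=e_1+\cdots+e_5$, write $|u|$
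for the sum of the coordinates of $u\in U$, and set $A:=\{u\in U\mid |u|=0\}$. In the permutation
lattice on the ordered pairs $[ij]$ with $i\neq j$, consider the sublattice
\[
C:=\Big\{\sum c_{ij}[ij]\ \Big|\ \sum c_{ij}(e_j-e_i)=0\Big\}
\]
of rank $16$. The invariants of the diagonal torus in $K(\Sigma)$ are generated by the $x_i$, the
$y_{ii}$, and the Laurent monomials $\prod y_{ij}^{c_{ij}}$ with exponents in $C$. We arrive at the
description of Procesi and Formanek:
\begin{equation}\label{eq:formanek}
F\cong K(C\oplus U\oplus U)^G.
\end{equation}

Transposition of matrices preserves $\Sigma$, and acts on $C$ by $[ij]\mapsto[ji]$. Denote by $J$ the
sublattice of $C$ on which it acts as $-1$. To describe $J$, put $W:=\Lambda^2U$ and define
\[
\partial:W\to A,\qquad \partial(u\wedge v):=|u|v-|v|u.
\]
The map $e_i\wedge e_j\mapsto[ij]-[ji]$ identifies $\ker\partial$ with $J$. We have
$W=\Lambda^2A\oplus(e_5\wedge A)$ as groups, and $\partial(e_5\wedge a)=a$ for $a\in A$. Therefore
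\[
J=\ker\partial=\Lambda^2A.
\]
This is the lattice of integral cycles in the complete graph on five vertices, and it has rank six.

Let $E$ be the permutation lattice on the ten unordered pairs $\{i,j\}$, and define $d:E\to U$ by
$d\{i,j\}:=e_i+e_j$. The map $C\to E$ induced by $[ij]\mapsto\{i,j\}$ has kernel $J$. Its image is
\[
E_0:=\{x\in E\mid d(x)\in 2U\}.
\]
Indeed, the image is clearly contained in $E_0$. It contains $2E$ and all triangles, and the
triangles span the cycle space of the complete graph modulo~$2$. Now consider
\[
\pi:E\oplus U\oplus\mz\to U,\qquad \pi(x,u,t):=d(x)-2u+ts.
\]
It has the equivariant section $e_i\mapsto\big(-\sum_{j\neq i}\{i,j\},\,-2e_i,\,1\big)$, because
$d\big(\sum_{j\neq i}\{i,j\}\big)=s+3e_i$. If $\pi(x,u,t)=0$, then summing the coordinates shows that
$t$ is even, and so $x\in E_0$. Conversely, $x\in E_0$ and $t\in2\mz$ determine a unique $u$ with
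$\pi(x,u,t)=0$. Thus $\ker\pi\cong E_0\oplus\mz$, and
\[
E_0\oplus U\oplus\mz\cong E\oplus U\oplus\mz.
\]
Consequently the quotient of $C\oplus U\oplus\mz$ by $J$ is a permutation lattice of rank $16$.
Applying Proposition~\ref{prop:signed}, then Proposition~\ref{prop:split}~(a), and then
Proposition~\ref{prop:signed} again, we get
\[
C\oplus U\oplus U\ \approx\ (C\oplus U\oplus\mz)\oplus\mz^4\ \approx\
J\oplus(E\oplus U\oplus\mz)\oplus\mz^4\ \approx\ J\oplus\mz^{20}.
\]
In view of (\ref{eq:formanek}), this establishes the following result (cf.\ \cite{lrrs}).

\begin{theorem}\label{thm:reduction}
There is a $K$-isomorphism $F\cong K(J\oplus\mz^{20})^G$.
\end{theorem}

\begin{remark}{\rm
(i) When $Y$ is diagonal too, the quintic $\det(t_1X+t_2Y+t_3I)=0$ is a union of five lines. If these
are in general position, the dual graph is the complete graph on five vertices. So the generalized
Jacobian of the curve is the torus with character lattice $J$, and $K(J)$ is its function field.

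(ii) For $n=3$ the corresponding lattice has rank one, with generator
$y_{12}y_{23}y_{31}/(y_{21}y_{32}y_{13})$. Transposition changes the sign of the generator $Q$ of
degree nine in \cite{domokos-drensky} and fixes the other generators. The defining relation found
there expresses $Q^2$ through the latter, and is the Weierstrass equation of the Jacobian of the
cubic. Thus $J$ takes over the role of $Q$.}
\end{remark}

\section{Rationality in arbitrary characteristic}\label{sec:rational}

Let $\varepsilon$ be the lattice of rank one on which $G$ acts by the sign character. For a lattice
$M$ put
\[
M^-:=M\otimes\varepsilon,\qquad M^{\uparrow}:=M\otimes\mz[G/\alt].
\]
The lattice $M^{\uparrow}$ is induced from the restriction of $M$ to $\alt$. In particular
$(M^-)^{\uparrow}\cong M^{\uparrow}$. The basis $e_i\wedge e_j$ shows that $W^-$ and $W^{\uparrow}$
are signed permutation lattices, of ranks $10$ and $20$. The following fact is special to five
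letters.

\begin{proposition}\label{prop:pentagons}
The lattice $J$ has a basis permuted by $\alt$ up to signs. Hence $J^{\uparrow}$ is a signed
permutation lattice of rank $12$. Moreover, both $J$ and $J^{\uparrow}$ have a basis permuted by a
Sylow $5$-subgroup of $G$.
\end{proposition}

\begin{proof}
To a $5$-cycle $c\in G$ assign the oriented pentagon
\[
p(c):=\sum_{i=1}^5e_i\wedge e_{c(i)}\in J.
\]
We have $g\cdot p(c)=p(gcg^{-1})$ and $p(c^{-1})=-p(c)$. The $\alt$-conjugacy class of $(12345)$ has
twelve elements and is closed under inversion. So it yields six pentagons up to sign, and $\alt$
permutes them up to sign. They are listed in the Appendix, where each member of a $\mz$-basis of $J$
is written as an integral combination of them. As $J$ has rank six, they form a basis.

A lattice induced from a signed permutation lattice is a signed permutation lattice. Finally, no
element of odd order sends a non-zero vector to its negative. So for a group of order five the signs
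of a signed permutation basis can be adjusted to give a permutation basis.
\end{proof}

Put $B:=U/\mz s$. The standard bilinear form on $U$ identifies $B$ with the dual lattice $A^*$. The
exterior product $\Lambda^2A\times\Lambda^2A\to\Lambda^4A\cong\varepsilon$ is a perfect pairing, so
\[
\Lambda^2B\cong(\Lambda^2A)^*\cong J^-.
\]
Since $s$ is a member of a $\mz$-basis of $U$, we obtain an exact sequence
\begin{equation}\label{eq:basic}
0\to B\to W\to J^-\to 0,
\end{equation}
in which the first map is $u\mapsto u\wedge s$. We have $\partial(u\wedge s)=|u|s-5u$. Thus $-\partial$,
followed by the natural map $A\to B$, is a $G$-homomorphism $W\to B$ that restricts to multiplication
by $5$ on $B$. This property is preserved when (\ref{eq:basic}) is tensored with a lattice. Tensoring
with $\varepsilon$ and with $\mz[G/\alt]$ gives the exact sequences
\[
0\to B^-\to W^-\to J\to 0,\qquad 0\to B^{\uparrow}\to W^{\uparrow}\to J^{\uparrow}\to 0.
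\]
By Proposition~\ref{prop:pentagons}, both satisfy condition (b) of Proposition~\ref{prop:split} with
$p=5$. Therefore
\begin{eqnarray}
W^-&\approx&B^-\oplus J,\label{eq:first}\\
W^{\uparrow}&\approx&B^{\uparrow}\oplus J^{\uparrow}.\label{eq:second}
\end{eqnarray}

We need one more relation, coming from the prime $2$. Let $a,b$ be the two cosets of $\alt$ in $G$.
There is an exact sequence $0\to\varepsilon\to\mz[G/\alt]\to\mz\to0$, where $\varepsilon$ is spanned by
$a-b$. The $G$-homomorphism $\mz[G/\alt]\to\varepsilon$ given by $a\mapsto a-b$ and $b\mapsto b-a$ is
multiplication by $2$ on $\varepsilon$. Tensor this sequence with $B$:
\[
0\to B^-\to B^{\uparrow}\to B\to 0.
\]
The images of $e_1,\ldots,e_4$ form a basis of $B$. It is permuted by $S_4$, which contains a Sylow
$2$-subgroup of $G$. So Proposition~\ref{prop:split}~(b) applies with $p=2$, and gives
\begin{equation}\label{eq:third}
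B^{\uparrow}\approx B^-\oplus B.
\end{equation}

\begin{theorem}\label{thm:main}
We have $J\oplus\mz^{20}\approx B\oplus\mz^{22}$. Consequently, over any infinite field $K$, the field
$F$ of $GL_5\times GL_5$-invariants of triples of $5\times5$ matrices is purely transcendental over
$K$, of transcendence degree $26$.
\end{theorem}

\begin{proof}
The lattices $J$ and $B$ are faithful. The lattices $W^{\uparrow}$ and $W^-\oplus J^{\uparrow}$ are
signed permutation lattices, of ranks $20$ and $10+12=22$. Hence
\begin{align*}
J\oplus\mz^{20}
&\approx J\oplus W^{\uparrow} &&\mbox{by Proposition~\ref{prop:signed}}\\
&\approx J\oplus B^{\uparrow}\oplus J^{\uparrow} &&\mbox{by (\ref{eq:second})}\\
&\approx (J\oplus B^-)\oplus B\oplus J^{\uparrow} &&\mbox{by (\ref{eq:third})}\\
&\approx W^-\oplus B\oplus J^{\uparrow} &&\mbox{by (\ref{eq:first})}\\
&\approx B\oplus\mz^{22} &&\mbox{by Proposition~\ref{prop:signed}.}
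\end{align*}
By Theorem~\ref{thm:reduction} it follows that $F\cong K(B)^G(z_1,\ldots,z_{22})$, where the $z_i$ are
indeterminates.

The field $K(B)$ has transcendence degree four. It is generated by five elements $b_1,\ldots,b_5$
with product $1$, and $G$ permutes them. Let $\sigma_1,\ldots,\sigma_4$ be their first four elementary
symmetric functions. Then $K(B)$ is the splitting field of
\[
t^5-\sigma_1t^4+\sigma_2t^3-\sigma_3t^2+\sigma_4t-1
\]
over $K(\sigma_1,\ldots,\sigma_4)$, so its degree over this subfield is at most $120$. Its degree over
$K(B)^G$ equals $120$. Thus $K(B)^G=K(\sigma_1,\ldots,\sigma_4)$, and
\[
F\cong K(\sigma_1,\ldots,\sigma_4,z_1,\ldots,z_{22})
\]
with $26$ algebraically independent generators.
\end{proof}

\begin{remark}{\rm
(i) Propositions~\ref{prop:signed} and \ref{prop:split} do not use that $K$ is infinite. So the
equivalence $J\oplus\mz^{20}\approx B\oplus\mz^{22}$ can be realized over the prime field.

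(ii) The first step of the proof uses all twenty indeterminates supplied by
Theorem~\ref{thm:reduction}. We do not know whether the subfield $K(J)^G$ is itself rational.

(iii) The argument rests on Proposition~\ref{prop:pentagons}, and we make no claim about pairs of
matrices of size $n\geq6$.}
\end{remark}

\section{Conjugation invariants of $5\times 5$ matrices}\label{sec:conjugation}

By the specialization (\ref{eq:specialization}), Theorem~\ref{thm:main} answers Procesi's question for
matrices of size five.

\begin{corollary}\label{cor:procesi}
Let $K$ be an infinite field and $m\geq2$. Then $Z_{5,m}$, the center of the generic division algebra
of degree five on $m$ generators, is purely transcendental over $K$, of transcendence degree $25m-24$.
\end{corollary}

\begin{proof}
For $m=2$ we have $Z_{5,2}\cong F$. For larger $m$ diagonalize the first matrix as in
Section~\ref{sec:lines}, and let $(y_{ij})$ be the second. Each further matrix $(w_{ij})$ contributes
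the $25$ torus invariants $w_{ii}$ and $w_{ij}/y_{ij}$, $i\neq j$, and these are permuted by $G$. Thus
\[
Z_{5,m}\cong K(C\oplus U\oplus U\oplus P)^G
\]
for a permutation lattice $P$ of rank $25(m-2)$. By Proposition~\ref{prop:signed} and
(\ref{eq:formanek}), this field is purely transcendental over $F$ of degree $25(m-2)$.
\end{proof}

\begin{corollary}\label{cor:semi}
For $m\geq3$ the field of fractions of the algebra of semi-invariants $K[M_5^m]^{SL_5\times SL_5}$ is
purely transcendental over $K$.
\end{corollary}

\begin{proof}
The group $SL_5\times SL_5$ is connected and has no non-trivial characters, so the field in question is
$K(M_5^m)^{SL_5\times SL_5}$. Use $A_m$ and the matrices $A_m^{-1}A_i$, $i<m$, as coordinates. The
first factor of the group changes only $A_m$, and its invariants in $A_m$ are the functions of
$\det A_m$. The second factor fixes $\det A_m$ and conjugates the remaining matrices. So the field is
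$Z_{5,m-1}(\det A_m)$, with $\det A_m$ transcendental over $Z_{5,m-1}$.
\end{proof}

Several moduli spaces are known to be birational to spaces of matrices modulo conjugation. For
simplicity we now take $K=\mc$. We use the following three results.

Van den Bergh \cite{vandenbergh} (see also \cite{beauville}) identified $Z_{n,2}$ with the function
field of the variety of pairs consisting of a smooth plane curve of degree $n$ and a line bundle of
degree $g-1$ on it, where $g$ is the genus. Schofield \cite{schofield2} proved that the moduli space of
representations of a quiver, whose dimension vector is a Schur root with greatest common divisor $h$,
is birational to the space of a suitable number of $h\times h$ matrices modulo conjugation. In
\cite{schofield3} he obtained the same conclusion for moduli spaces of stable vector bundles on
$\mpp^2$. Here $h$ is the largest integer dividing the class of the bundles in the Grothendieck group.

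\begin{corollary}\label{cor:moduli}
The following complex varieties are rational:
\begin{itemize}
\item[(i)] the universal Jacobian over the space of smooth quintic curves in $\mpp^2$;
\item[(ii)] the moduli space of representations of a quiver, for any Schur root whose coordinates have
greatest common divisor $5$;
\item[(iii)] any non-empty moduli space of stable vector bundles on $\mpp^2$ whose class in the
Grothendieck group is five times a primitive class.
\end{itemize}
\end{corollary}

\begin{proof}
A smooth plane quintic has $g-1=5$. Tensoring with $\mathcal{O}(-1)$ therefore identifies the line
bundles of degree $g-1$ with those of degree zero, simultaneously for all such curves. The three
statements now follow from the results just quoted and Corollary~\ref{cor:procesi}.
\end{proof}

\bigskip
\noindent{\bf Appendix.} The six elements
\[
\tau_{ij}:=(e_i-e_5)\wedge(e_j-e_5),\qquad 1\leq i<j\leq4,
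\]
form a $\mz$-basis of $J=\Lambda^2A$. The coefficient of $\tau_{ij}$ in an element of $J$ equals its
coefficient of $e_i\wedge e_j$. The $\alt$-conjugates of $(12345)$ are the cycles $(a\,b\,c\,d\,5)$ with
$abcd$ an even arrangement of $1234$. Up to sign they give the pentagons
\[
\begin{array}{lcl}
p_1:=p((12345))=\tau_{12}+\tau_{23}+\tau_{34}, &\quad& p_4:=p((21435))=-\tau_{12}+\tau_{14}-\tau_{34},\\
p_2:=p((13425))=\tau_{13}-\tau_{24}+\tau_{34}, && p_5:=p((23145))=-\tau_{13}+\tau_{14}+\tau_{23},\\
p_3:=p((14235))=\tau_{14}+\tau_{23}-\tau_{24}, && p_6:=p((31245))=\tau_{12}-\tau_{13}+\tau_{24}.
\end{array}
\]
The inverse substitution is integral:
\[
\begin{array}{lclcl}
\tau_{12}=p_3-p_5+p_6, &\quad& \tau_{13}=p_1+p_4-p_5, &\quad& \tau_{14}=p_2+p_4+p_6,\\
\tau_{23}=p_1-p_2-p_6, && \tau_{24}=p_1-p_3+p_4, && \tau_{34}=p_2-p_3+p_5.
\end{array}
\]

\end{document}
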